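\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\tA}{{\widetilde A}}
\newcommand{\tG}{{\widetilde G}}
\newcommand{\seq}{\subseteq}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[The rectification threshold]%
  {Small $h$-fold sumsets in prime-order groups: \\ the rectification threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
Let $h\ge2$, and let $n$ be the least positive integer with
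$\binom{n+h-2}{h-1}\ge4K$. We prove that every set $A\seq\F_p$ with
$|hA|\le K|A|$ and $|A|<h^{-12n}p$ is Freiman isomorphic, of order $h$, to a
set of integers. The exponent has the right order of magnitude, uniformly in
$h$ and $K$. The underlying result is a version of Freiman's theorem, valid
in any abelian group, with dimension $O(n)$ and volume $h^{O(n)}|A|$. For
sets of tripling $K$ it gives dimension $O(\sqrt K)$ and volume
$e^{O(\sqrt K)}|A|$.

The proof is algebraic and does not use Fourier bias.
\end{abstract}

\maketitle

\section{Introduction. Summary of Results}

For a finite, non-empty subset $A$ of an abelian group and an integer
$h\ge1$, we write
  $$ hA := \{a_1+\dotsb+a_h\colon a_1,\dotsc,a_h\in A\}. $$
A map from $A$ to an abelian group is a \emph{Freiman homomorphism of order
$h$} if it preserves all relations $a_1+\dotsb+a_h=a_1'+\dotsb+a_h'$. It is a
\emph{Freiman isomorphism of order $h$} onto its image if it is injective and
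its inverse has the same property. A subset of the group $\F_p$ of prime
order $p$ is \emph{$h$-rectifiable} if it is isomorphic in this sense to a set
of integers.

Most inverse theorems in $\F_p$ are obtained by rectifying the set, or a large
part of it, and then appealing to a theorem about the integers. This is how
Freiman proved his $2.4$-theorem~\cite{b:f}, and how Lev and
Shkredov~\cite{b:ls} raised the constant to $2.59$ for sums and $2.6$ for
differences, for sets of density below $0.0045$. See~\cite{b:lse,b:g} for
later developments. Behind these results lies a general question: up to what
density does a set with few sums behave like a set of integers? The standard
answer, which improves on Bilu, Lev, and Ruzsa~\cite{b:blr}, is the following.

\begin{theorem}[Green--Ruzsa~\cite{b:gr}]\label{t:gr}
If $A\seq\F_p$ satisfies $|2A|\le K|A|$ and $|A|\le(16hK)^{-12K^2}p$, then $A$
is $h$-rectifiable.
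\end{theorem}

The question is closely related to the bounds in Freiman's theorem, which
places a set of doubling $K$ in a progression of bounded rank and bounded
relative size. After the work of Chang~\cite{b:c}, Schoen~\cite{b:sch}, and
Sanders~\cite{b:sa2}, the rank and the logarithm of the relative size are
known to be at most $K(\log K)^{O(1)}$. See~\cite{b:fei,b:hkl} for recent work
on the Bogolyubov--Ruzsa lemma, on which such estimates depend. Sets with
$|hA|$ small for a large value of $h$ were studied by Szemer\'edi and
Vu~\cite{b:sv} and by Sanders~\cite{b:sa1}.

We answer the question, up to an absolute constant in the exponent, for every
number of summands. The answer is governed by the quantity
\begin{equation}\label{e:n}
  n=n(h,K) := \min\Big\{\nu\ge1\colon \binom{\nu+h-2}{h-1}\ge4K\Big\},
\end{equation}
where $h\ge2$ and $K\ge1$. Thus $n(2,K)=\lceil4K\rceil$ and
$n(3,K)\le\lceil\sqrt{8K}\rceil$. In general,
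  $$ 2\le n\le\big\lceil(4(h-1)!\,K)^{1/(h-1)}\big\rceil. $$

\begin{theorem}\label{t:rect}
Let $p$ be a prime and $h\ge2$. Suppose that a non-empty set $A\seq\F_p$
satisfies $|hA|\le K|A|$, and let $n=n(h,K)$.
\begin{itemize}
\item[(i)] If $|hA|<(22h)^{-2n}p$, and in particular if $|A|<h^{-12n}p$, then
  $A$ is $h$-rectifiable.
\item[(ii)] The set $A$ lies in an arithmetic progression with at most
  $66h\,(|hA|/p)^{1/(2n)}p+1$ terms.
\end{itemize}
\end{theorem}

A variant of a classical example shows that the density $h^{-\Theta(n)}$ is
the true threshold.

\begin{theorem}\label{t:sharp}
Let $h,q\ge2$ be integers, let $K\ge h$, and let $n=n(h,K)$. For every
sufficiently large prime $p$ there is a set $A\seq\F_p$ with $|hA|\le K|A|$
and $|A|\le4q^{2-n/4}p$ which is not $q$-rectifiable.
\end{theorem}

Taking $q=h$ we match Theorem~\ref{t:rect} uniformly in $h$ and $K$. Taking
$q=2$ we see that, for fixed $h$, the threshold for ordinary rectifiability is
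  $$ \exp\big(-\Theta_h(K^{1/(h-1)})\big). $$
It is therefore exponential in the doubling coefficient, but only exponential
in the square root of the tripling coefficient.

Theorem~\ref{t:rect} follows from a structure theorem which holds in every
abelian group. Translate $A$ so that $0\in A$. Let $\tG$ be the abelian group
generated by symbols $\tilde a$, for $a\in A$, subject to $\tilde0=0$ and to
  $$ \tilde a_1+\dotsb+\tilde a_h=\tilde a_1'+\dotsb+\tilde a_h'
     \quad\text{whenever}\quad a_1+\dotsb+a_h=a_1'+\dotsb+a_h'. $$
This is the universal ambient group of order $h$; see~\cite[Section~5.5]{b:tv}.
Write $\tG\cong\Z^d\times T$ with $T$ finite. Let $P\seq\R^d$ be the convex
hull of the projection of $\tA:=\{\tilde a\colon a\in A\}$. The
\emph{dimension} and the \emph{volume} of $A$, of order $h$, are
  $$ \dim_h(A):=d \quad\text{and}\quad \Vol_h(A):=|T|\,d!\vol(P), $$
with $\vol(P)=1$ if $d=0$.

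\begin{theorem}\label{t:vol}
Let $h\ge2$. Suppose that a finite, non-empty subset $A$ of an abelian group
satisfies $|hA|\le K|A|$, and let $n=n(h,K)$. Then
  $$ \dim_h(A)\le 2n-2 \quad\text{and}\quad \Vol_h(A)\le(22h)^{2n}|hA|. $$
Consequently, $A$ is Freiman isomorphic of order $h$ to a subset of
$(P\cap\Z^d)\times T$, and the latter set has at most $2n(22h)^{2n}|hA|$
elements. Moreover, if $\dim_h(A)=0$, then $mA$ is a coset of a subgroup for
$m=3h(2n+1)+1$.
\end{theorem}

Here too the exponent is right up to a constant factor: for $K\ge h$ there are
arbitrarily large sets of integers with $|hA|\le K|A|$ and
$\Vol_h(A)\ge\frac12h^{n/4-3}|A|$.

On the way we show that the size of one sumset controls the growth of all
later ones.

\begin{theorem}\label{t:growth}
Under the assumptions of Theorem~\ref{t:vol}, for every $m\ge h$ we have
  $$ |mA|\le|m\tA|\le2\binom{m-h+n}{n-1}^2\,|(h-1)A|. $$
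\end{theorem}

We do not determine the constants in the exponents. In particular, we do not
obtain the exact volume conjectured by Freiman for $h=2$, and for doubling
below $3$ our density restriction is far stronger than that of~\cite{b:ls}.

We regard $|mA|$ as a Hilbert function, following Khovanskii~\cite{b:kh}. The
connection between small Hilbert functions and small degree is the subject of
higher Castelnuovo theory~\cite{b:egh}; for linear analogues of Freiman's
theorem see~\cite{b:bcz}. The proof, given in Section~\ref{s:proofs}, has two
steps. First we prove a covering lemma in the spirit of Chang's~\cite{b:c},
with generic elements of the group algebra in place of translates. It reduces
the problem from $|A|$ variables to about $2n$. Then we construct
interpolating polynomials whose degree depends only on $h$ and on this reduced
number of variables. In the appendix we apply the same argument to projective
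varieties.

\section{Notation and the Toolbox}

All vector spaces are complex. For subspaces $V$ and $W$ of a commutative
algebra, $VW$ is the span of the products $vw$ with $v\in V$ and $w\in W$.
Powers are defined accordingly, with $V^0=\C$.

The rule $\tilde a\mapsto a$ extends to a homomorphism on $\tG$. Hence
$a\mapsto\tilde a$ is a Freiman isomorphism of order $h$, and $|j\tA|=|jA|$ for
$j\le h$. If $V$ is the span of $\tA$ in the group algebra $\C[\tG]$, then
  $$ \dim V^j=|j\tA|,\quad j\ge1. $$
By a \emph{character} of $\tG$ we mean any homomorphism $\tG\to\C^\times$. We
view the elements of $\C[\tG]$ as functions on the set of characters. This set
is a union of $|T|$ copies of $(\C^\times)^d$, and correspondingly $\C[\tG]$
is a product of $|T|$ rings of Laurent polynomials. We call these rings its
\emph{components}.

We need the following classical results. In each of them $d\ge1$, the finite
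set $S\seq\Z^d$ is not contained in an affine hyperplane, and $P$ is its
convex hull.

\begin{theorem}[Kouchnirenko~\cite{b:ko}]\label{t:ko}
A generic system of $d$ Laurent polynomials with exponents in $S$ has exactly
$d!\vol(P)$ distinct zeros in $(\C^\times)^d$.
\end{theorem}

\begin{theorem}[Blichfeldt~\cite{b:bl}]\label{t:bl}
We have $|P\cap\Z^d|\le d!\vol(P)+d$.
\end{theorem}

\begin{theorem}[Rogers--Shephard~\cite{b:rs}; Kuperberg~\cite{b:ku}]\label{t:cg}
The body $P-P$ and its polar satisfy $\vol(P-P)\le4^d\vol(P)$ and
$\vol(P-P)\vol((P-P)^\circ)\ge\pi^d/d!$.
\end{theorem}

The next lemma deals with zero divisors in $\C[\tG]$.

\begin{lemma}\label{l:trace}
Let $\Pi$ be the projection of $\C[\tG]$ onto the product of $\theta|T|$ of
its components. If $E$ is the span of a finite subset of $\tG$, then
$\dim\Pi E\ge\theta\dim E$.
\end{lemma}

\begin{proof}
Declare the elements of $\tG$ orthonormal. The map $\Pi$ is multiplication by
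a sum of $\theta|T|$ primitive idempotents of $\C[T]$. It is therefore an
orthogonal projection whose diagonal entries all equal $\theta$. Its
compression to $E$ has trace $\theta\dim E$ and eigenvalues in $[0,1]$, so its
rank is at least $\theta\dim E$.
\end{proof}

Finally, let $V$ be a space of functions on a finite set $\Gamma$. We say that
a linear functional $\xi$ on $V$ is \emph{$j$-multiplicative} if the rule
  $$ v_1\dotsm v_j\mapsto\xi(v_1)\dotsm\xi(v_j) $$
defines a linear functional on $V^j$. Such functionals form an algebraic
subset of $V^*$, which contains the evaluations $\ev_\gamma$ for all
$\gamma\in\Gamma$. A point $\gamma$ is \emph{$h$-isolated} if every
$h$-multiplicative functional sufficiently close to $\ev_\gamma$ is a scalar
multiple of $\ev_\gamma$.

\section{Proofs of Theorems~\ref{t:rect}--\ref{t:growth}}\label{s:proofs}

We begin with the covering lemma. The last step of its proof extends to higher
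order a standard argument on matrices of maximal rank in a linear space;
cf.~Flanders~\cite{b:fl}.

\begin{lemma}\label{l:cover}
Let $V$ and $W$ be finite-dimensional subspaces of a commutative algebra, and
let $s,n\ge1$. There are subspaces $U\seq V$ and $W_0\seq W$ such that
  $$ \dim U\le n,\qquad \dim(W/W_0)\le\binom{n+s-1}{s}^{-1}\dim(V^sW), $$
and $V^sW_0\seq UV^{s-1}W$.
\end{lemma}

\begin{proof}
For $f=(f_1,\dotsc,f_n)\in V^{\oplus n}$ put
  $$ J(f):=f_1V^{s-1}W+\dotsb+f_{n-1}V^{s-1}W, $$
and let $L_f\colon W\to V^sW/J(f)$ be multiplication by $f_n^s$. The
dimensions of $J(f)$ and of $J(f)+f_n^sW$ are both maximal on a non-empty
Zariski-open set $\Omega\seq V^{\oplus n}$. On $\Omega$ the rank of $L_f$ has
a constant value $r$. Fix $f\in\Omega$, let $U$ be the span of
$f_1,\dotsc,f_n$, and let $W_0:=\ker L_f$.

To bound $r$, choose a complement $W_1$ of $W_0$ in $W$. Those $f'\in\Omega$
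for which $L_{f'}$ is injective on $W_1$ form a Zariski-open set $\Omega_1$
containing $f$. We claim that a relation
\begin{equation}\label{e:syz}
  \sum_{|\mu|=s}f^\mu w_\mu=0,\qquad w_\mu\in W_1,
\end{equation}
where $\mu$ runs over the multi-indices of degree $s$ in $n$ variables, forces
all $w_\mu$ to vanish. Suppose not. Then the $W_1$-valued polynomial
$Q(x):=\sum x^\mu w_\mu$ on $\C^n$ is non-zero. Since $\mathrm{GL}_n(\C)$ is
irreducible, it contains a matrix $M$ such that $f':=M^{-1}f\in\Omega_1$ and
$Q(x)\ne0$, where $x$ is the last column of $M$. Substituting $f=Mf'$
into~\eqref{e:syz} and reducing modulo $J(f')$, we get $L_{f'}Q(x)=0$. This
contradiction proves the claim. Hence $\binom{n+s-1}{s}r\le\dim(V^sW)$.

Now let $v\in V$ and $w_0\in W_0$. For small $t$ the tuple
$(f_1,\dotsc,f_{n-1},f_n+tv)$ lies in $\Omega$. Thus multiplication by
$(f_n+tv)^s$, as a map $W\to V^sW/J(f)$, has constant rank near $t=0$. It
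follows that there is a power series $w(t)=w_0+tw_1+\dotsb$, with coefficients
in $W$, such that $(f_n+tv)^sw(t)\in J(f)$. The coefficient of $t^s$ gives
  $$ v^sw_0+\sum_{i=0}^{s-1}\binom si f_n^{s-i}v^iw_{s-i}\in J(f), $$
so that $v^sw_0\in UV^{s-1}W$. The powers $v^s$ span $V^s$, and the lemma
follows.
\end{proof}

One application of the lemma leaves part of $V$ uncovered. A second
application removes this defect at the price of a denominator.

\begin{corollary}\label{c:cover}
Let $V$ be a non-zero, finite-dimensional subspace of a commutative algebra
with $\dim V^h\le K\dim V$, and let $n=n(h,K)$. There are subspaces
$U_1,U_2,V_2\seq V$ with $\dim U_1,\dim U_2\le n$ and
$\dim V_2\ge\frac12\dim V$ such that, for every $g\in V_2$,
\begin{equation}\label{e:cover}
  gV^h\seq U_1U_2V^{h-1}.
\end{equation}
Furthermore, for $g\in V_2$ and $m\ge h$,
\begin{equation}\label{e:growth}
  \dim(g^{m-h+1}V^m)\le\binom{m-h+n}{n-1}^2\dim V^{h-1}.
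\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:cover} with $s=h-1$, first to $W=V$ and then to the
resulting subspace. We obtain $U_1,U_2$ and $V_2\seq V_1\seq V$ with
  $$ V^{h-1}V_1\seq U_1V^{h-1}\quad\text{and}\quad
     V^{h-1}V_2\seq U_2V^{h-2}V_1. $$
By~\eqref{e:n}, each step decreases the dimension by at most $\frac14\dim V$.
Multiplying the second inclusion by $V$ and using the first, we
get~\eqref{e:cover}. By induction, $g^jV^{h-1+j}\seq U_1^jU_2^jV^{h-1}$ for all
$j\ge1$. Since $\dim U_i^j\le\binom{j+n-1}{n-1}$, this gives~\eqref{e:growth}.
\end{proof}

We turn to interpolation. The next lemma says that, under an inclusion such
as~\eqref{e:cover}, relations of degree $O(h)$ suffice to eliminate all the
variables outside $U$. It is a form of the flat extension argument of Curto
and Fialkow~\cite{b:cf}.

\begin{lemma}\label{l:flat}
Let $U\seq V$ be spaces of functions on a finite set $\Gamma$, with $1\in U$.
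Let $h\ge2$, $F:=V^{h-1}$, and $N:=2h+2$, and suppose that $V^h\seq U^2F$. Let
$Z$ be the kernel of the multiplication map $\Sym^N(U)\otimes F\to\C^\Gamma$.
For $x\in U^*$, let $Z(x)\seq F$ be obtained from $Z$ by evaluating the first
factor at $x$. If $x(1)=1$ and $Z(x)\ne F$, then $x$ extends to an
$(h+1)$-multiplicative functional on $V$.
\end{lemma}

\begin{proof}
Let $y$ be a non-zero functional on $F$ vanishing on $Z(x)$. Then
  $$ \psi(u_1\dotsm u_Nw):=x(u_1)\dotsm x(u_N)\,y(w),
       \qquad u_i\in U,\ w\in F, $$
is a well-defined functional on $U^NF$. It extends $y$, and it satisfies
\begin{equation}\label{e:eigen}
  \psi(uz)=x(u)\psi(z),\qquad u\in U,\ z\in U^{N-1}F.
\end{equation}
By induction, $V^{h-1+j}\seq U^{2j}F$. In particular $V^{2h}\seq U^NF$ and
$V^{2h-1}\seq U^{N-2}F$.

Given $w\in V^h$, write $w=\sum u_iu_i'w_i$ with $u_i,u_i'\in U$ and
$w_i\in F$, and set $w^\flat:=\sum x(u_i)x(u_i')w_i\in F$. By~\eqref{e:eigen},
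\begin{equation}\label{e:flat}
  \psi(wz)=\psi(w^\flat z),\qquad w,z\in V^h.
\end{equation}

Let $H$ be the quotient of $F$ by the radical of the symmetric bilinear form
$\langle w,z\rangle:=\psi(wz)$. Since $\langle w,1\rangle=y(w)$, we have
$H\ne0$. For $v\in V$, define an operator $M_v$ on $H$ by
  $$ \langle M_vw,z\rangle=\psi(vwz),\qquad w,z\in F. $$
This is legitimate: by~\eqref{e:flat}, the right-hand side equals both
$\langle(vw)^\flat,z\rangle$ and $\langle w,(vz)^\flat\rangle$. The operator
$M_v$ depends linearly on $v$, and it sends the class of $w$ to that of
$(vw)^\flat$. Applying~\eqref{e:flat} again,
  $$ \langle M_vM_{v'}w,z\rangle=\psi((v'w)^\flat\,vz)=\psi(vv'wz). $$
Hence the operators $M_v$ commute.

Let $e\in H$ be the class of $1$. Then $M_{v_1}\dotsm M_{v_{h-1}}e$ is the
class of $v_1\dotsm v_{h-1}$. Therefore $e$ is a cyclic vector, and
  $$ \langle M_{v_1}\dotsm M_{v_{h+1}}e,z\rangle=\psi(v_1\dotsm v_{h+1}z),
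       \qquad z\in F. $$
So every linear relation among products of $h+1$ elements of $V$ holds for the
corresponding operators on $e$, and hence on all of $H$. The eigenvalues
$\xi(v)$ of the $M_v$ at a common eigenvector thus form an
$(h+1)$-multiplicative functional. By~\eqref{e:eigen}, $M_u$ is the scalar
$x(u)$ for $u\in U$, so $\xi$ extends $x$.
\end{proof}

The degree in the following lemma does not depend on $\dim V$. We achieve this
by tensoring several square presentations of $V^{h-1}$, rather than working
with their determinants, which have large degree. The use of complexes that
are not everywhere exact to bound regularity is familiar from the work of
Gruson, Lazarsfeld, and Peskine~\cite{b:glp}.

\begin{lemma}\label{l:sep}
Let $V$ be a space of functions on a finite set $\Gamma$ such that no two of
the functionals $\ev_\beta$, $\beta\in\Gamma$, are proportional. Suppose that
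$g\in U\seq V$, $\dim U\le D$, and $gV^h\seq U^2V^{h-1}$, where $h\ge2$. If
$\gamma\in\Gamma$ is $h$-isolated and $g(\gamma)\ne0$, then the indicator
function of $\gamma$ belongs to $V^{3hD+1}$.
\end{lemma}

\begin{proof}
Remove from $\Gamma$ the zeros of $g$, and divide all functions in $V$ by $g$.
The point $\gamma$ stays $h$-isolated. It thus suffices to show that, if
$g=1$, the indicator of $\gamma$ lies in $V^{3hD}$; one further factor of $g$
then takes care of the removed points. We use the notation $F,N,Z$ of
Lemma~\ref{l:flat}.

Let $Y$ be the algebraic set of all $(h+1)$-multiplicative $\xi\in V^*$ with
$\xi(1)=1$. Its elements are also $h$-multiplicative, so $\ev_\gamma$ is an
isolated point of $Y$. For each $v$ in a basis of $V$, express $v^h$ as an
element of $U^2V^{h-1}$ and apply $\xi\in Y$. For any fixed norms this gives
$\|\xi\|^h\ll\|\xi|_U\|^2\|\xi\|^{h-1}$; that is,
\begin{equation}\label{e:proper}
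  \|\xi\|\ll\|\xi|_U\|^2,\qquad \xi\in Y.
\end{equation}
The points of $Y$ which agree with $\ev_\gamma$ on $U$ therefore form a bounded
algebraic set, which must be finite. After adjoining one more element of $V$
to $U$, we can assume that $\ev_\gamma$ is the only such point. Decreasing $D$
if necessary, we now have $\dim U=D+1$. We can assume that $D\ge1$, as
otherwise $\Gamma=\{\gamma\}$.

For $\beta\in\Gamma$ let $x_\beta:=\ev_\beta|_U$. Then $x_\beta\ne x_\gamma$
for $\beta\ne\gamma$. Moreover, $x_\gamma$ is isolated among the restrictions
to $U$ of the points of $Y$. Indeed, if $\xi_j\in Y$ and
$\xi_j|_U\to x_\gamma$, then the $\xi_j$ are bounded by~\eqref{e:proper}, and
their only limit point is $\ev_\gamma$. Hence $\xi_j=\ev_\gamma$ for large $j$.
By Lemma~\ref{l:flat}, we conclude that
\begin{equation}\label{e:full}
  Z(x)=F\quad\text{for all $x\ne x_\gamma$ near $x_\gamma$ with $x(1)=1$}.
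\end{equation}

We work on the space $\PP^D$ of lines in $U^*$, with the affine chart $x(1)=1$.
A linear map $\varphi\colon F\to Z$ can be viewed as a square matrix of forms
of degree $N$, and so as a map of sheaves
  $$ \varphi\colon F\otimes\cO(-N)\to F\otimes\cO. $$
If $Z(x)=F$, then $\varphi(x)$ is invertible for generic $\varphi$. We choose
$\varphi_1,\dotsc,\varphi_D$ in turn, as follows. Consider the common zero set
of $\det\varphi_1,\dotsc,\det\varphi_{i-1}$. By~\eqref{e:full}, each of its
positive-dimensional components through $x_\gamma$ contains a point with
$Z(x)=F$. Pick one such point on each of these components, and take
$\varphi_i$ invertible at all of them. The local dimension at $x_\gamma$, if
positive, drops at each step. As a result, $x_\gamma$ has an affine open
neighbourhood $X_2$, inside our chart, in which the $D$ determinants have no
other common zero. Let $X_1:=\PP^D\setminus\{x_\gamma\}$.

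Put $t:=D(N-1)$, and consider the complex
  $$ \cK:=\cO(t)\otimes\bigotimes_{i=1}^D
       \Big[F\otimes\cO(-N)\xrightarrow{\ \varphi_i\ }F\otimes\cO\Big], $$
placed in degrees $-D,\dotsc,0$. Let $\cQ$ be the cokernel of
$\cK^{-1}\to\cK^0$.

Every term of $\cK$ is a sum of line bundles of degree at least $t-DN=-D$, and
these have no higher cohomology on $\PP^D$. The hypercohomology
$\HH^0(\PP^D,\cK)$ is therefore a quotient of
  $$ H^0(\PP^D,\cK^0)=\Sym^t(U)\otimes F^{\otimes D}. $$
On the other hand, $\cK$ is exact wherever one of the $\varphi_i$ is
invertible, and in particular on $X_1\cap X_2$. The Mayer--Vietoris sequence
gives
  $$ \HH^0(\PP^D,\cK)=\HH^0(X_1,\cK)\oplus\HH^0(X_2,\cK), $$
and $\HH^0(X_2,\cK)=H^0(X_2,\cQ)$ since $X_2$ is affine. Hence there exists
$\sigma\in\Sym^t(U)\otimes F^{\otimes D}$ whose image in $\cQ$ vanishes on
$X_1$ and equals the class of $1\otimes\dotsb\otimes1$ on $X_2$.

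Multiplying out $\sigma$, we obtain a function in
  $$ U^tF^D\seq V^{D(2h+1)+D(h-1)}=V^{3hD}. $$
Its value at $\beta\in\Gamma$ is $\ev_\beta^{\otimes D}(\sigma(x_\beta))$. By
the definition of $Z$, the functional $\ev_\beta$ on $F$ vanishes on
$Z(x_\beta)$, and so on the image of each $\varphi_i(x_\beta)$. Thus
$\ev_\beta^{\otimes D}$ factors through the fibre of $\cQ$ at $x_\beta$. The
value in question is therefore $1$ if $\beta=\gamma$, and $0$ otherwise.
\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{t:growth}]
The first inequality holds because $mA$ is the image of $m\tA$ under a
homomorphism. For the second, let $V$ be the span of $\tA$ in $\C[\tG]$, and
apply Corollary~\ref{c:cover}. Let $\Pi$ be the projection onto those
components of $\C[\tG]$ in which $V_2$ has a non-zero image, and let
$\theta|T|$ be their number. Since $1-\Pi$ annihilates $V_2$,
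Lemma~\ref{l:trace} gives
  $$ (1-\theta)\dim V\le\dim(1-\Pi)V\le\tfrac12\dim V. $$
Thus $\theta\ge\frac12$.

A generic $g\in V_2$ is non-zero in each of these components, and the
components are integral domains. By Lemma~\ref{l:trace} again,
  $$ \dim(g^{m-h+1}V^m)=\dim\Pi V^m\ge\tfrac12|m\tA|. $$
The result now follows from~\eqref{e:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:vol}]
The projection of $\tA$ to $\Z^d$ contains $d+1$ affinely independent points,
so $|m\tA|\ge\binom{m+d}{d}$. Letting $m\to\infty$ in Theorem~\ref{t:growth},
we get $d\le2n-2$.

Let $V$ be the span of $\tA$, choose generic $\ell_1,\dotsc,\ell_d\in V$, and
let $\Gamma$ be the set of characters at which they all vanish. If $d=0$, then
$\Gamma$ consists of all characters. Otherwise, we apply Theorem~\ref{t:ko} on
each of the $|T|$ copies of $(\C^\times)^d$. In both cases,
  $$ |\Gamma|=\Vol_h(A). $$

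We check the assumptions of Lemma~\ref{l:sep} for the restriction of $V$ to
$\Gamma$ and for an arbitrary $\gamma\in\Gamma$. Since $\tA$ contains $0$ and
generates $\tG$, evaluations at distinct characters are not proportional.

Next, let $\xi$ be an $h$-multiplicative functional on $V|_\Gamma$ close to
$\ev_\gamma$. Then $\xi$ does not vanish at any element of $\tA$. The map
$\tilde a\mapsto\xi(\tilde a)/\xi(\tilde0)$ respects the defining relations of
$\tG$, so it extends to a character. All the $\ell_i$ vanish at this
character, which therefore lies in the finite set $\Gamma$. Being close to
$\gamma$, it equals $\gamma$. Thus $\gamma$ is $h$-isolated.

Finally, Corollary~\ref{c:cover} provides $U_1,U_2$ and $g\ne0$
satisfying~\eqref{e:cover}. The group of characters acts transitively on
itself by translations, and the induced automorphisms of $\C[\tG]$ preserve
$V$. Applying one of them to $U_1,U_2$, and $g$, we can assume that
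$g(\gamma)\ne0$. We take $U:=U_1+U_2+\C g$ and $D:=2n+1$.

Let $m:=3h(2n+1)+1$. By Lemma~\ref{l:sep}, the restriction of $V^m$ to $\Gamma$
contains the indicator of every point. Hence
  $$ \Vol_h(A)\le|m\tA|. $$
If $d=0$, this means that $m\tA=\tG$, and so $mA$ is a coset.

Put $j:=m-h+1=6hn+2h+2$. Since $h,n\ge2$, we have $j+n\le8hn$, and therefore
\begin{equation}\label{e:binom}
  \binom{m-h+n}{n-1}=\frac n{j+n}\binom{j+n}{n}\le\frac12(8eh)^n
     \le\frac12(22h)^n.
\end{equation}
Theorem~\ref{t:growth} now gives $\Vol_h(A)\le(22h)^{2n}|hA|$. By
Theorem~\ref{t:bl}, the set $(P\cap\Z^d)\times T$, which contains $\tA$, has at
most $(d+1)\Vol_h(A)$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rect}]
We can assume that $0\in A$ and $|A|\ge2$. We can also assume that
$|hA|<(22h)^{-2n}p$, as otherwise (ii) is trivial. This inequality does follow
from $|A|<h^{-12n}p$, because $K\le\binom{n+h-2}{h-1}\le h^n$ and
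$(22h)^2\le h^{11}$.

By Theorem~\ref{t:vol} we have $|T|\le\Vol_h(A)<p$. The surjection
$\tG\to\F_p$ therefore vanishes on $T$ and factors through a surjection
$\rho\colon\Z^d\to\F_p$; in particular, $d\ge1$. Let $S$ be the projection of
$\tA$ to $\Z^d$. The maps $A\to S$ and $\rho\colon S\to A$ are mutually inverse
Freiman homomorphisms of order $h$. Every finite subset of $\Z^d$ is Freiman
isomorphic of order $h$ to a set of integers, and (i) follows.

To prove (ii), let $\Lambda$ be the lattice of those $\lambda\in\R^d$ for which
there is $r\in\F_p$ with
  $$ \langle\lambda,x\rangle\equiv r\rho(x)/p\pmod 1,\qquad x\in\Z^d. $$
It contains $\Z^d$ with index $p$. Theorem~\ref{t:cg} shows that
$\vol((P-P)^\circ)\ge(\pi/4)^d/\Vol_h(A)$. By Minkowski's theorem there is a
non-zero $\lambda\in\Lambda$ whose values on $P$ lie in an interval of length
at most
  $$ \frac8\pi\Big(\frac{\Vol_h(A)}p\Big)^{1/d}
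       \le3\Big(\frac{\Vol_h(A)}p\Big)^{1/(2n)}
       \le66h\Big(\frac{|hA|}p\Big)^{1/(2n)}=:w. $$
If $w\ge1$, there is nothing to prove. If $w<1$, then $\lambda\notin\Z^d$,
since a non-zero integer vector takes at least two integer values on $S$. The
corresponding $r$ is thus non-zero, and the dilate $\{ra\colon a\in A\}$ lies
in an interval of at most $wp+1$ residues.
\end{proof}

The sets in the next proof, an interval followed by a geometric progression,
go back to Freiman~\cite{b:f} in the case $q=2$.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Let $c\ge0$ be the largest integer with $\binom{c+h}{h-1}\le K$. The function
$b(\nu):=\binom{\nu+h-2}{h-1}$ satisfies $b(c+3)>K$ and $b(4\nu)\ge4b(\nu)$.
Hence $n\le4(c+3)$.

For an integer $l\ge c+2$ let
  $$ B:=\{0,1,\dotsc,l\}\cup\{ql,q^2l,\dotsc,q^cl\}\seq\Z. $$
Sorting the sums by the number of summands taken from $\{0,\dotsc,l\}$, we see
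that $|hB|$ is at most the coefficient of $x^h$ in
$(1-x)^{-c}\sum_{i\ge0}(il+1)x^i$. Therefore
  $$ |hB|\le l\binom{c+h}{h-1}+\binom{c+h}{h}
       \le(l+c+1)\binom{c+h}{h-1}\le K|B|. $$

Every Freiman homomorphism $\phi$ of order $q$ on $B$ with $\phi(0)=0$ has the
form $\phi(x)=x\phi(1)$. This is clear on $\{0,\dotsc,l\}$. It extends to the
other elements because the sum of $q$ copies of $q^il$ equals
$q^{i+1}l+0+\dotsb+0$. For $q=h$ it follows that
$\Vol_h(B)=h^cl\ge\frac12h^{n/4-3}|B|$, as claimed after Theorem~\ref{t:vol}.

Now let $p$ be large, take $l:=\lceil p/q^{c+1}\rceil$, and let $A$ be the
reduction of $B$ modulo $p$. Then $|A|=|B|\le2l\le4q^{2-n/4}p$ and
$|hA|\le K|A|$. The integer $r:=q^{c+1}l-p$ lies in $\{0,\dotsc,l\}$, and in
$\F_p$ the sum of $q$ copies of $q^cl$ equals $r+0+\dotsb+0$. A Freiman
homomorphism $\phi\colon A\to\Z$ of order $q$ with $\phi(0)=0$ therefore
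satisfies $p\phi(1)=0$, and so is constant. Thus $A$ is not $q$-rectifiable.
\end{proof}

\appendix
\section{Arbitrary varieties}

Corollary~\ref{c:cover} and Lemma~\ref{l:sep} make no use of a group
structure, and they give the following counterpart of Theorem~\ref{t:vol}.

\begin{theorem}
Let $h\ge2$, and let $X\seq\PP^{k-1}$ be a complex projective variety, not
contained in a hyperplane, which is an irreducible component of the common
zero set of some forms of degree $h$. If the Hilbert function of $X$ satisfies
$H_X(h)\le Kk$, then, with $n=n(h,K)$,
  $$ \dim X\le2n-2\quad\text{and}\quad\deg X\le(22h)^{2n}Kk. $$
\end{theorem}

\begin{proof}
Apply Corollary~\ref{c:cover} to the space $V$ of linear forms in the
homogeneous coordinate ring of $X$, and fix a non-zero $g\in V_2$. The ring is
a domain, so~\eqref{e:growth} gives
  $$ H_X(m)\le\binom{m-h+n}{n-1}^2Kk,\qquad m\ge h. $$
This bounds the dimension.

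A generic linear subspace of codimension $\dim X$ meets $X$ in a set $\Gamma$
of $\deg X$ points. None of them is a zero of $g$, and none lies on another
component of the common zero set. Choosing representatives in $\C^k$, we view
$V$ as a space of functions on $\Gamma$; every point of $\Gamma$ is then
$h$-isolated. Lemma~\ref{l:sep} gives $\deg X\le H_X(m)$ for $m=3h(2n+1)+1$,
and we conclude by~\eqref{e:binom}.
\end{proof}

\end{document}
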